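# Monoidal categorification of cluster algebras for arbitrary quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every skew-symmetric quantum seed we attach an abelian monoidal category of finite length in which all quantum cluster monomials are classes of real simple objects. Its Grothendieck ring lies between the cluster algebra and the upper cluster algebra, and equals the latter if there is a reddening sequence. The construction also applies to large classes of skew-symmetrizable seeds, for which we prove the quantum positivity conjecture.

## 1. Introduction

### Known results

Caldero and Keller [CK] identified the cluster variables of an acyclic quiver with the indecomposable rigid objects of its cluster category. Additive categorifications are now available for all quivers [DWZ].

Fomin and Zelevinsky's original aim was to understand bases like the dual canonical basis. For this purpose Hernandez and Leclerc [HL] introduced *monoidal categorification*. We use the term in the now usual sense of [KKKO]: an abelian monoidal category of finite length whose Grothendieck ring is the given algebra, and in which every cluster monomial is the class of a real simple object. A simple object $L$ is *real* if $L\otimes L$ is simple.

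Such categories have been found only for special families:

- seeds from quantum affine algebras [HL, Na, Q1, KKOP];
- unipotent cells of symmetric Kac–Moody type [KKKO];
- certain Coulomb branches [CW, Li];
- simply-laced braid varieties [Bi].

For acyclic quivers there is a closely related construction [KQ].

More is known about the numerical consequences. Classical Laurent positivity holds for all skew-symmetrizable seeds [LS, GHKK]. For skew-symmetric seeds, Davison [Da] proved quantum Laurent positivity, and Davison–Mandel [DM] proved strong positivity of quantum theta functions. Common triangular bases exist whenever there is a reddening sequence [FL].

For skew-symmetrizable seeds, quantum positivity is known only in special cases. These include unpunctured orbifolds [Hu] and rank three [Ta]. The latter paper relies on an announced theorem for mutation-acyclic seeds.

### New results

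Let $\mathcal A\subseteq\mathcal U$ be a quantum cluster algebra and its upper cluster algebra over $\mathbb Z[v^{\pm1}]$, with frozen variables inverted [BZ]. Let $B$ be the exchange matrix and $(d_i)$ its symmetrizer. Consider two conditions.

- **(P)** All ratios $d_i/d_j$ are integer powers of a single prime.
- **(A)** $B$ is mutation equivalent to an acyclic matrix.

Condition (P) includes the skew-symmetric case, where all $d_i$ are equal and the quiver is arbitrary.

**Theorem A.** *Assume (P) or (A). There is a graded abelian monoidal category $\mathcal C$ of finite length, with exact tensor product, such that:*

1. *$\mathcal A\subseteq K_0(\mathcal C)\subseteq\mathcal U$ as $\mathbb Z[v^{\pm1}]$-algebras.*
2. *Every quantum cluster monomial is the class of a real simple object.*
3. *Up to a power of $v$, the class of each simple object is bar-invariant and has Laurent coefficients in $\mathbb N[v^{\pm1}]$ in every seed.*
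4. *If there is a reddening sequence, then $K_0(\mathcal C)=\mathcal U$.*

Thus $\mathcal A$ has a monoidal categorification whenever $\mathcal A=\mathcal U$, and $\mathcal U$ has one whenever there is a reddening sequence. The simple objects then give a basis that contains all cluster monomials and has positive structure constants.

The same statements hold at $v=1$ for classical seeds of full rank, for example with principal coefficients. In particular they cover all locally acyclic cluster algebras of full rank satisfying (P), since these have $\mathcal A=\mathcal U$ [M1].

**Theorem B.** *Quantum cluster monomials have coefficients in $\mathbb N[v^{\pm1}]$ in every seed under (P), under (A), and for the seeds of double Bott–Samelson cells of any symmetrizable Kac–Moody type.*

The last class includes double Bruhat cells. Case (P) contains Davison's positivity theorem, and our proof of it uses only linear algebra.

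We do not prove quantum positivity for every skew-symmetrizable matrix (see Remark 5.3). Nor do we claim that every real simple object is a cluster monomial.

### Method and credit

We use simple highest weight modules $L(g)$ for a graded variant of the shifted quiver Yangians of [GLY]; compare [Ne]. We mutate them by an analogue of an odd reflection. For certain symmetric quivers, mutation was related to odd reflections in [Ba].

The objects of $\mathcal C$ are equivariant bimodules over a spherical shuffle algebra. Gaiotto, Grygoryev and Li [GGL] conjectured that bimodules of this kind model line defects in gauge theory, and that idea is theirs.

The main new steps are the mutation theorem (Theorem 4.1) and a depth argument showing that the bimodules form an abelian category whose simple objects are the $L(g)$ (Section 6).

## 2. Conventions

Let $I\subseteq\tilde I$ be the sets of mutable indices and of all indices. Let $M=\mathbb Z^{\tilde I}$, with basis $\varepsilon_i$. A quantum seed has an exchange matrix $(b_{ij})$ with columns $\beta_j\in M$ for $j\in I$, and a skew form $\Lambda$ with
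$$\Lambda(\beta_i,m)=d_im_i .$$
Hence $d_ib_{ij}=-d_jb_{ji}$, and the $\beta_i$ are linearly independent. Put $M^+=\sum_i\mathbb N\beta_i$.

The quantum torus has basis $X^m$, with $X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}$. Call $g\in M$ *dominant* if $g_i\ge0$ for all $i\in I$. The cluster monomials of the seed are the $X^g$ with $g$ dominant.

Fix $k\in I$, and denote the data of the mutated seed by primes. Let $\tau$ be the involution $\tau m=m+m_k([\beta_k]_+-2\varepsilon_k)$. Then $\beta_k'=-\beta_k$, and $\beta_j'=\tau\beta_j+[-b_{kj}]_+\beta_k$ for $j\ne k$.

Let $Y$ be the linear operator, on either torus, that subtracts $\beta_k$ from exponents. Put $\Pi_N=\prod_{r=1}^N(1+v^{d_k(N+1-2r)}Y)$. The mutation rule of [BZ, §4] reads
$$X'^{\,m}=\Pi_NX^{\tau m},\qquad X^m=\Pi_NX'^{\,\tau m}\qquad\text{if }m_k=N\ge0.\tag{2.1}$$

Tropical mutation is $\mu_k(g)=\tau g+[-g_k]_+\beta_k$. It negates $g_k$, and replaces every other $g_i$ by
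$$g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+.\tag{2.2}$$
Mutating back returns $g$.

Write $\equiv$ for equality of mutable coordinates. A mutation sequence from $t$ to $t^*$ is *reddening* if there is a permutation $\sigma$ such that it carries each $-\varepsilon_i$ to a vector $\equiv\varepsilon_{\sigma i}$.

We use the following standard consequence of sign-coherence and tropical duality; see [GHKK, NZ] and [Q2, §2]. For a reddening sequence, the monomial $X^{*m}$ of $t^*$ expands in $t$ as a series with leading exponent $\gamma m$ and all exponents in $\gamma m+M^+$. Here $\gamma$ is a linear automorphism of $M$ fixing the frozen basis vectors, and
$$\gamma\varepsilon_{\sigma i}\equiv-\varepsilon_i,\qquad \gamma\beta^*_{\sigma i}=-\beta_i.\tag{2.3}$$

Throughout, $\Bbbk$ is an algebraically closed field and $\operatorname{Res}$ is the coefficient of $z^{-1}$. For a space $V$ graded by *weights* in $M$ and *degrees* in $\mathbb Z$, put
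$$\operatorname{ch}V=\sum_{m,n}\dim V_{m,n}\,v^nX^m.$$

## 3. Highest weight modules

A variable attached to $i\in I$ has degree $2d_i$. A **kernel** is a family of homogeneous rational functions $\varphi_{ij}(z,w)$, with $z$ attached to $i$ and $w$ to $j$, such that
$$\varphi_{ii}=1,\qquad\varphi_{ij}(z,w)\varphi_{ji}(w,z)=1,\qquad\varphi_{ij}(z,0)\in\Bbbk^\times z^{b_{ij}}.$$
We expand $\varphi_{ij}$ in $\Bbbk[w]((z^{-1}))$. To *rescale* a kernel is to multiply $\varphi_{ij}$ and $\varphi_{ji}$, for $i\ne j$, by mutually inverse constants.

A **representation** is an $M\times\mathbb Z$-graded space $V$ with operators $e_i(p)$ and $f_i(p)$, linear in $p\in\Bbbk[z]$, and series $\psi_i(z)\in\operatorname{End}(V_m)((z^{-1}))$. On $V_m$ we require:

- $e_i(z^r)$ and $f_i(z^r)$ have weights $\beta_i$ and $-\beta_i$, and both have degree $d_i(2r+1+m_i)$;
- the coefficient of $z^s$ in $\psi_i$ has degree $2d_i(m_i-s)$.

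With $\kappa_{ii}=-1$ and $\kappa_{ij}=1$ for $i\ne j$, the relations are
$$f_i(q)e_j(p)-\kappa_{ij}e_j(p)f_i(q)=\delta_{ij}\operatorname{Res}(pq\psi_i),\tag{R1}$$
$$\psi_i(z)e_j(p)=e_j\big(\varphi_{ij}(z,\cdot)p\big)\psi_i(z).\tag{R2}$$
They are homogeneous because $d_ib_{ij}=-d_jb_{ji}$.

For a word $\mathbf i=(i_1,\dots,i_n)$, define $e_{\mathbf i}[Q]$ linearly in $Q\in\Bbbk[z_1,\dots,z_n]$ by
$$e_{\mathbf i}\Big[\prod_a z_a^{r_a}\Big]=e_{i_1}(z^{r_1})\cdots e_{i_n}(z^{r_n}).$$
We use the same notation for $f$. When letters are permuted, each keeps its variable.

Fix $g\in M$ and constants $c_i\in\Bbbk^\times$. The Verma module $\Delta(g)$ is freely generated by the $e_i(z^r)$ from a vector $\mathbf 1$ of weight $g$ and degree $0$. The other operators act on $e_{\mathbf i}[Q]\mathbf 1$ as follows.

- $\psi_i(z)$ multiplies $Q$ by $c_iz^{g_i}\prod_a\varphi_{ii_a}(z,z_a)$.
- $f_i(q)$ is a sum over the positions $a$ with $i_a=i$. The $a$-th term deletes that letter and replaces $Q$ by
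$$(-1)^{\#\{b<a:\,i_b=i\}}\operatorname{Res}_{z_a}\Big(c_i\,q(z_a)\,z_a^{g_i}\,Q\prod_{b>a}\varphi_{ii_b}(z_a,z_b)\Big).$$

These formulas give (R1), (R2), and also
$$f_j(p)\psi_i(z)=\psi_i(z)f_j\big(\varphi_{ij}(z,\cdot)p\big).\tag{R3}$$
The coefficients of all the $\psi_i$ commute. On weight $m$, the leading term of $\psi_i$ is a nonzero scalar times $z^{m_i}$.

Define a bilinear form by $\langle\mathbf 1,\mathbf 1\rangle=1$ and $\langle e_i(p)x,y\rangle=\langle x,f_i(p)y\rangle$, with distinct weights orthogonal. Relations (R1)–(R3) compute it, and they are invariant under reversing products and exchanging $e$ with $f$. So the form is symmetric and its radical is a subrepresentation. Let $L(g)$ be the quotient by the radical.

**Lemma 3.1.**

(a) *$\operatorname{ch}L(g)$ has leading term $X^g$ and exponents in $g+M^+$. Its coefficients lie in $\mathbb N[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$.*

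(b) *The character does not depend on the $c_i$ and is unchanged by rescaling.*

(c) *Let $x\ne0$ be a vector of weight $g$ and degree $0$ in a representation. If all $f_i(q)x=0$ and $\psi_ix=c_iz^{g_i}x$, then the span of the vectors $e_{\mathbf i}[Q]x$ surjects onto $L(g)$.*

(d) *In $L(g)$ we have $e_i(z^r)\mathbf 1=0$ for $r\ge[-g_i]_+$. So $\operatorname{ch}L(g)=X^g$ for dominant $g$.*

(e) *On $L(g)$ we have $e_i(p)^2=f_i(p)^2=0$. If $i\ne j$, and both $Q$ and $Q\varphi_{ij}$ are polynomials, then*
$$e_{ij}[Q]=e_{ji}[Q\varphi_{ij}],\qquad f_{ji}[Q]=f_{ij}[Q\varphi_{ij}].$$

*Proof.* (a) Each weight space of $\Delta(g)$ is bounded below in degree and has finite-dimensional graded pieces. The form pairs degree $n$ with degree $-n$.

(b) Let $n_j$ denote the coefficient of $\beta_j$ in $m-g$. Scaling $f_i$ and $\psi_i$ changes $c_i$. Multiplying $e_i,\psi_i$ by $c^{n_j}$ and $f_j,\psi_j$ by $c^{-n_i}$ rescales $\varphi_{ij}$ by $c$.

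(c) The kernel of the map from $\Delta(g)$ is $f$-stable and misses weight $g$. So it lies in the radical.

(d) All the $f_j(q)$ kill these vectors.

(e) In $\Delta(g)$, take the span of the following vectors:

- words with two adjacent equal letters, whose polynomial is symmetric in those two variables;
- differences obtained by inserting the claimed relation for $e_{ij}$ into a word.

This span is $f$-stable. The terms that delete one of the two distinguished letters cancel, and all other terms have the same form as before. So the span lies in the radical. The relations for $f$ follow by taking adjoints. ∎

For example, if $I=\{k\}$, then $L(g)$ is an exterior algebra on $[-g_k]_+$ generators. By (2.1) its character is a cluster monomial.

## 4. The mutation theorem

Call $k$ **regular** for $\varphi$ if, for every $j$, either $\varphi_{kj}$ or $\varphi_{kj}^{-1}$ is a polynomial. Put
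$$J_+=\{j\ne k:b_{kj}\ge0\},\qquad J_-=\{j:b_{kj}<0\},\qquad b_j=|b_{kj}|.$$
After rescaling, $\varphi_j:=\varphi_{kj}$ equals $\pi_j^{\pm1}$ for $j\in J_\pm$. Here $\pi_j(z,w)$ is monic of degree $b_j$ in $z$, and $\pi_j(0,w)\ne0$.

For $j\in J_-$ and $l\in J_+$, let $R_{jl}(w,u)$ be the determinant of multiplication by $\pi_l(z,u)$ on $\Bbbk[w,u][z]/(\pi_j(z,w))$. This is a resultant. Define $\varphi'=\mu_k\varphi$ by three rules:

- invert all $\varphi_{kj}$ and $\varphi_{jk}$;
- for $j\in J_-$ and $l\in J_+$, multiply $\varphi_{jl}$ by $R_{jl}$ and divide $\varphi_{lj}$ by it;
- leave the other entries unchanged.

Up to nonzero constants, $R_{jl}(w,0)=w^{b_{jk}b_{kl}}$ and $R_{jl}(0,u)=u^{b_{lk}b_{kj}}$. So $\varphi'$ is a kernel for the mutated seed. The index $k$ is regular for $\varphi'$, and $\mu_k\varphi'$ is a rescaling of $\varphi$. Write $L'$ for the modules attached to $\varphi'$.

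**Theorem 4.1.** *Suppose that $k$ is regular and $L(g)$ is finite-dimensional. Then $L'(\mu_kg)$ is finite-dimensional, and $\operatorname{ch}L(g)=\operatorname{ch}L'(\mu_kg)$ in the ambient skew field.*

*Proof.* Put $V=L(g)$ and $\Psi=\psi_k$. For degree reasons, $e_i(z^r)$ and $f_i(z^r)$ vanish on $V$ for large $r$, and all $\psi_i^{\pm1}$ are Laurent polynomials. The coefficients of $\Psi$ commute with $e_k$ and $f_k$. We will construct a representation for $\varphi'$ inside the tensor product of $V$ with a Fock space.

**Step 1: the Fock space.** Let $\mathcal F$ have as basis the wedges $z^{s_1}\wedge z^{s_2}\wedge\cdots$, where $s_1<s_2<\cdots$ are eventually consecutive integers. Put $\Omega_c=z^{-c}\wedge z^{-c+1}\wedge\cdots$. Let $\mathcal F_c$ be spanned by the wedges obtained from $\Omega_c$ by lowering finitely many exponents.

For $p\in\Bbbk[z^{\pm1}]$, let $a(p)$ be wedging with $p$, and let $a^*(p)$ be contraction with $\operatorname{Res}(p\,\cdot)$. Their anticommutator is $\{a(p),a^*(q)\}=\operatorname{Res}pq$.

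Multiplication by $\varphi_j(z,w)^{-1}$ is a shift composed with a unitriangular map. Applied to all factors of a wedge, it defines an invertible operator $\Gamma_j(w)$ on $\mathcal F[[w]]$. This operator raises $c$ by $b_{kj}$ and satisfies
$$a(p)\Gamma_j=\Gamma_ja(p\varphi_j),\qquad a^*(p)\Gamma_j=\Gamma_ja^*(p/\varphi_j).\tag{4.1}$$

Let $W=V\otimes\mathcal F$. Let $a$ and $a^*$ act on it with the sign $(-1)^{n_k}$. They then anticommute with $e_k,f_k$ and commute with the other operators on $V$.

Give $V_m\otimes\mathcal F_c$ the weight $m'=\tau m+c\beta_k$. Give $x\otimes\Omega_c$ the degree $\deg x-d_kc(c+m_k)$, and let lowering an exponent by one lower the degree by $2d_k$. Then $a(z^s)$ has degree $d_k(2s+1-m_k)$, and $a^*(z^s)$ has degree $d_k(2s+1+m_k)$.

**Step 2: a space with the right character.** For polynomials $p$ put
$$E(p)=e_k(p)+a(p\Psi),\qquad F(p)=f_k(p)-a^*(p).$$
By (R1) and Lemma 3.1(e), these operators square to zero and all anticommute. Both $E(z^r)$ and $F(z^r)$ have degree $d_k(2r+1+m_k)$. Each vector is killed by almost all of them. Let $V'\subseteq W$ be their common kernel.

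The $F(z^r)$ and the $-a(z^{-r-1})$, for $r\ge0$, satisfy the canonical anticommutation relations. So $W$ is the exterior algebra on the latter operators, tensored with $\bigcap\ker F$. On $\bigcap\ker F$, the same argument applies to the $E(z^r)$ and the $a^*(z^{-r-1}\Psi^{-1})$. Hence
$$W\cong\textstyle\bigwedge\big(a(z^{-r}),\,a^*(z^{-r}\Psi^{-1}):r\ge1\big)\otimes V'.$$
On the other hand, $W$ is freely generated from $V\otimes\Omega_0$ by the $a(z^{-r})$ and $a^*(z^{-r})$, $r\ge1$.

Compare the two descriptions on the part where $m_k=N$. Writing $\tau\operatorname{ch}V$ for the result of replacing $X^m$ by $X'^{\,\tau m}$, we get on that part
$$\prod_{r\ge1}\big(1+v^{d_k(1-2r-N)}Y\big)\operatorname{ch}V'=\prod_{r\ge1}\big(1+v^{d_k(1-2r+N)}Y\big)\,\tau\operatorname{ch}V.$$
Thus $\operatorname{ch}V'=\Pi_N\,\tau\operatorname{ch}V$ there if $N\ge0$, and $\Pi_{-N}\operatorname{ch}V'=\tau\operatorname{ch}V$ if $N<0$. So $V'$ is finite-dimensional, and by (2.1)
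$$\operatorname{ch}V'=\operatorname{ch}V,\qquad\nu(V')=\nu(V),\qquad\text{where }\nu(V)=\sum_m2^{m_k/2}\dim V_m.\tag{4.2}$$

**Step 3: the new operators.** For $j\ne k$ write $\Gamma_j=\sum_n\Gamma_{j,n}w^n$, and put
$$\tilde f_j(q)=\sum_nf_j(qw^n)\Gamma_{j,n},\qquad\tilde\psi_j(w)=\psi_j(w)\Gamma_j(w).$$
Relations (R1)–(R3), Lemma 3.1(e) and (4.1) give
$$\begin{aligned}
E(p)e_j&=e_jE(p\varphi_j),&F(p)e_j&=e_jF(p),\\
E(p)\tilde f_j&=\tilde f_jE(p),&F(p)\tilde f_j&=\tilde f_jF(p/\varphi_j),\\
E(p)\tilde\psi_j&=\tilde\psi_jE(p\varphi_j),\qquad&F(p)\tilde\psi_j&=\tilde\psi_jF(p/\varphi_j).
\end{aligned}\tag{4.3}$$
Each identity holds whenever the arguments on both sides lie in $\Bbbk[z,w]$. Powers of $w$ are absorbed into the argument of $e_j$ or $\tilde f_j$.

For $j\in J_-$ let $E_j=E(1)E(z)\cdots E(z^{b_j-1})$ and $F_j=1$. For $j\in J_+$ let $F_j=F(1)F(z)\cdots F(z^{b_j-1})$ and $E_j=1$. Define
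$$e_j'=E_je_j,\qquad f_j'=F_j\tilde f_j,\qquad\psi_j'=E_jF_j\tilde\psi_j,$$
$$e_k'(p)=a^*(p\Psi^{-1}),\qquad f_k'(p)=a(p),\qquad\psi_k'=\Psi^{-1}.$$

These operators preserve $V'$. For the index $k$, this holds because polynomials have no residue. For $j\in J_-$, (4.3) shows that $\tilde f_j$ preserves $V'$. It also shows that $e_jV'$ and $\tilde\psi_jV'$ are killed by all $F(p)$ and all $E(\pi_jp)$. Division with remainder by $\pi_j$ then shows that $E_j$ maps these spaces into $V'$. The case $j\in J_+$ is the same, with $E,e$ and $F,\tilde f$ exchanged.

The new operators have the weights required for the mutated seed. To check degrees, note that on $V_m\otimes\mathcal F_c$ we have $m_k'=-m_k$ and $m_j'=m_j+m_k[b_{jk}]_++cb_{jk}$. The degrees for the index $k$ follow directly from Step 1. For $j\neq k$, using $d_kb_{kj}=-d_jb_{jk}$, we find:

- $e_j(w^r)$ has degree $d_j(2r+1+m_j+cb_{jk})$, and $E_j$ then adds $d_jm_k[b_{jk}]_+$.
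- $\tilde f_j(w^r)$ has degree $d_j(2r+1+m_j+(c+m_k)b_{jk})$, and $F_j$ then adds $d_jm_k[-b_{jk}]_+$.
- $E_jF_j\Gamma_{j,n}$ has degree $2d_j(m_j'-m_j-n)$.

These are the required degrees. In particular $\psi_j'$ is a Laurent polynomial on $V'$, and all $e_i'(z^r)$ vanish on $V'$ for large $r$.

**Step 4: the relations.** We claim that (R1) and (R2) hold on $V'$, with $\kappa$ and $\varphi$ replaced as in the following table. In the table, $j\in J_-$ and $l\in J_+$.

| indices | sign in (R1) | factor in (R2) |
|---|---|---|
| both in $J_-$, both in $J_+$, or $(k,k)$ | unchanged | unchanged |
| $(j,l)$ | $1$ | $\varphi_{jl}R_{jl}$ |
| $(l,j)$ | $(-1)^{b_jb_l}$ | $(-1)^{b_jb_l}\varphi_{lj}/R_{jl}$ |
| $(k,l)$ | $1$ | $\varphi_l^{-1}$ |
| $(l,k)$ | $(-1)^{b_l}$ | $(-1)^{b_l}\varphi_l$ |
| $(k,j)$ | $(-1)^{b_j}$ | $\varphi_j^{-1}$ |
| $(j,k)$ | $1$ | $(-1)^{b_j}\varphi_j$ |

For any $i,i'\ne k$, (4.3) gives $f_i'e_{i'}'=F_iE_{i'}\tilde f_ie_{i'}$ and $e_{i'}'f_i'=E_{i'}F_ie_{i'}\tilde f_i$. This proves (R1) for such pairs.

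Relation (R2) for two indices in $J_+$ is immediate from (4.3). For $i,j\in J_-$, possibly equal, let $G=E(1)\cdots E(z^{b_i+b_j-1})$. Since $\pi_i$ is monic,
$$\psi_i'e_j'=E_i\,E(\pi_i)E(z\pi_i)\cdots E(z^{b_j-1}\pi_i)\,\tilde\psi_ie_j=G\,\tilde\psi_ie_j .$$
In the same way $e_j'\psi_i'=G\,e_j\tilde\psi_i$. So the factor is $\varphi_{ij}$.

Now let $j\in J_-$ and $l\in J_+$. On $\tilde\psi_jV'$ and $e_jV'$, the operator $E(p)$ depends only on $p$ modulo $\pi_j$. So on these spaces $E(\pi_l)\cdots E(z^{b_j-1}\pi_l)=R_{jl}E_j$. Therefore
$$\psi_j'e_l'=\varphi_{jl}E_je_l\tilde\psi_j=\varphi_{jl}R_{jl}\,e_l'\psi_j',$$
$$\varphi_{lj}\,e_j'\psi_l'=(-1)^{b_jb_l}F_lE_j\tilde\psi_le_j=(-1)^{b_jb_l}R_{jl}\,\psi_l'e_j'.$$
We may divide by $R_{jl}$, because $e_j'$ kills high powers of its variable and $R_{jl}(0,u)$ is a nonzero monomial.

For pairs involving $k$, we use the following facts, valid for $i\ne k$.

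- $\{e_k'(p),f_k'(q)\}=\operatorname{Res}pq\Psi^{-1}$, and $\Psi$ commutes with $e_k'$.
- $e_k'$ and $f_k'$ anticommute with $E$ and $F$.
- $f_k'$ commutes with $e_i$, and $e_k'$ commutes with $\tilde f_i$.
- $\Psi^{-1}e_i=\varphi_i^{-1}e_i\Psi^{-1}$.
- $\tilde\psi_ie_k'(p)=e_k'(p\varphi_i)\tilde\psi_i$ when both arguments are polynomials.

These give the remaining entries. For $i\in J_-$ we divide by $\pi_i$, as we did by $R_{jl}$.

Multiply $f_i'$ and $\psi_i'$ by $\prod_{j\ne i}(\kappa'_{ij})^{n_j'}$, where $\kappa'$ is the sign in the table and $n_j'$ is the coefficient of $\beta_j'$ in $m'-\mu_kg$. This restores the signs in (R1) and multiplies each factor in (R2), for $i\neq j$, by $\kappa'_{ij}$. So $V'$ becomes a representation for a rescaling of $\varphi'$.

**Step 5: the highest vector.** Put $n=[-g_k]_+$ and
$$x'=E(1)\cdots E(z^{n-1})(\mathbf 1\otimes\Omega_0).$$
By Lemma 3.1(d), $x'\in V'$. It has weight $\mu_kg$ and degree $0$.

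Its component in $V_g\otimes\mathcal F$ is a nonzero multiple of $\mathbf 1\otimes\Omega_n$. Its component in $V_{g+n\beta_k}\otimes\mathcal F$ is $y\otimes\Omega_0$, where $y=e_k(1)\cdots e_k(z^{n-1})\mathbf 1\ne0$.

The vector $x'$ is killed by $f_k'$, and by the other $f_j'$ for weight reasons. By Step 2 it spans its weight space. So $\psi_j'(w)x'$ is a scalar multiple of $w^{(\mu_kg)_j}x'$. We check that the scalar is nonzero. This is clear for $j=k$.

For $j\in J_+$, the component of $\psi_j'x'$ in $V_{g+n\beta_k}\otimes\mathcal F$ is
$$\pm\,\psi_jy\otimes a^*(1)\cdots a^*(z^{b_j-1})\Gamma_j\Omega_0.$$
The first factor is nonzero, and the second equals $\pm\Omega_0$ at $w=0$.

For $j\in J_-$, the component in $V_g\otimes\mathcal F$ is a nonzero multiple of
$$\mathbf 1\otimes\Gamma_j\big(z^{g_k}\pi_j^{-1}\wedge\dots\wedge z^{g_k+b_j-1}\pi_j^{-1}\wedge\Omega_n\big).$$
The polynomial $\pi_j$ has degree $b_j$ and is prime to $z$. So no nontrivial $\Bbbk((w))$-linear combination of these $b_j$ series is a Laurent polynomial in $z$. Hence the wedge is nonzero.

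**Step 6: conclusion.** By Lemma 3.1(b,c), $L'(\mu_kg)$ is a graded subquotient of $V'$. So it is finite-dimensional, and
$$\nu(L'(\mu_kg))\le\nu(V')=\nu(L(g)).$$
Mutating back gives the opposite inequality. Hence the subquotient is all of $V'$, and (4.2) finishes the proof. ∎

## 5. Proof of Theorem B

Call a kernel **nondegenerate** if every mutation sequence can be applied to it, that is, if each index is regular when its turn comes.

Suppose such a kernel exists. A cluster monomial is the character of a one-dimensional module in its own seed, by Lemma 3.1(d). By Theorem 4.1 it is the character of a module in every seed, so its coefficients lie in $\mathbb N[v^{\pm1}]$. It therefore suffices to find nondegenerate kernels.

Let $\delta=\gcd(d_i,d_j)$. The polynomial $C_{ij}=z^{d_j/\delta}-w^{d_i/\delta}$ is irreducible, with zero set $\{(s^{d_i},s^{d_j}):s\in\Bbbk\}$. The **standard kernel** has $\varphi_{ij}=C_{ij}^{\,b_{ij}\delta/d_j}$ whenever $b_{ij}\ge0$. Every index is regular for it.

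**Lemma 5.1.** *Suppose that, whenever $b_{jk}>0$ and $b_{kl}>0$, every $d_k$-th root of unity in $\Bbbk$ has order dividing $\operatorname{lcm}(d_j,d_l)$. Then the mutation at $k$ of the standard kernel is standard, up to rescaling.*

*Proof.* A zero of $R_{jl}$ has the form $(s^{d_j},(\omega s)^{d_l})$ with $\omega^{d_k}=1$. Write $\omega=\xi\eta$ with $\xi^{d_j}=\eta^{d_l}=1$. The zero is then $((\xi s)^{d_j},(\xi s)^{d_l})$. So $R_{jl}$ is a constant times a power of $C_{jl}$. ∎

Under (P), take the characteristic of $\Bbbk$ to be the given prime. If all $d_i$ are equal, any characteristic will do. The group of $d_i$-th roots of unity in $\Bbbk$ is then independent of $i$, so the standard kernel is nondegenerate. This proves case (P).

**Proposition 5.2.** *A kernel that can be mutated along one reddening sequence is nondegenerate. In that case every seed has a reddening sequence.*

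*Proof.* Let the sequence go from $t$ to $t^*$.

*Every index is regular at $t$.* Take $i\ne j$ with $b_{ij}\ge0$, and put $b=-b_{ji}$ and $g=-N(\varepsilon_i+\varepsilon_j)$. By Theorem 4.1, the characters of $L(-\varepsilon_i)$ and $L(-\varepsilon_j)$ are cluster monomials of $t^*$, and every cluster monomial of $t^*$ is the character of some $L(h)$. Comparing leading terms gives
$$\operatorname{ch}L(g)=\operatorname{ch}L(-\varepsilon_i)^N\operatorname{ch}L(-\varepsilon_j)^N\qquad\text{at }v=1.$$
Consider the weights obtained by adding $\beta_i$, $\beta_j$ and $\beta_i+\beta_j$ to the highest weight. By (R1) and (R2), their multiplicities are $1,0,b$ in $L(-\varepsilon_i)$ and $0,1,0$ in $L(-\varepsilon_j)$. Hence
$$\dim L(g)_{g+\beta_i+\beta_j}=N(N+b).$$

The vectors $e_j(w^s)e_i(z^r)\mathbf 1$ with $r<N$ and $s<N+b$ are independent, because (R1) pairs them triangularly with the $f$'s. So they form a basis. Thus $e_{ij}[1]\mathbf 1=e_{ji}[Q]\mathbf 1$ for some polynomial $Q$.

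Applying all $f_j(w^s)f_i(z^r)$ shows that $\varphi_{ij}$ and $Q$ have the same coefficients when both exponents are less than $N$. Since $N$ is arbitrary, $\varphi_{ij}$ contains no negative power of $z$. So it is a polynomial.

*Every index is regular at $t^*$.* The family $\varphi^{-1}$ is a kernel for $-B$, and inversion commutes with mutation up to rescaling. By (2.2), the reversed sequence is reddening for the negated matrices. So the preceding argument applies.

*Induction.* We can now mutate $\mu_k\varphi$ along the path $\mu_kt\to t\to t^*\to\mu_{\sigma k}t^*$. This path is again reddening (compare [M2]). Indeed, by (2.3), the new variable of $\mu_{\sigma k}t^*$ has leading exponent $\equiv\varepsilon_k-[\beta_k]_+$ in $t$. The map $\mu_k$ sends this to a vector $\equiv-\varepsilon_k$, and it fixes the other $-\varepsilon_i$. So the hypothesis passes to every neighbouring seed. ∎

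Lemma 5.1 and Proposition 5.2 settle the remaining cases, in any characteristic.

For an acyclic seed, mutate once at each vertex, always at a sink. This sequence is reddening by (2.2), and the hypothesis of Lemma 5.1 is vacuous at each step.

For a double Bott–Samelson cell, use the maximal green sequence of Shen–Weng [SW, §4]. Vertices are labelled by simple roots, and $d_k$ depends only on the label. Each mutation in that sequence interchanges two adjacent opposite letters with the same label. One monomial of its exchange relation involves only vertices with that label. So $d_k\in\{d_j,d_l\}$ whenever $b_{jk},b_{kl}>0$, and Lemma 5.1 applies at each step. This proves Theorem B. ∎

**Remark 5.3.** Some hypothesis is needed for this method. Take the oriented 4-cycle with $d=(1,2,1,3)$ and minimal entries; compare [LZ]. Mutating at $2$ and $4$ produces a kernel entry proportional to $(z^2-cw^2)/(z^3-c'w^3)$ with $cc'\ne0$. Neither polynomial divides the other over any field.

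## 6. The monoidal category

Assume (P) or (A). Choose $\Bbbk$ as in Section 5, and in case (A) choose an acyclic seed. Use the standard kernel. Put $\zeta_{ij}=\varphi_{ij}$ if $b_{ij}>0$, and $\zeta_{ij}=1$ otherwise. Then $\varphi_{ij}(z,w)=\zeta_{ij}(z,w)/\zeta_{ji}(w,z)$.

Fix a linear *height* function $M\to\mathbb Q$ taking the value $1$ on each $\beta_i$. We grade tensor products by
$$\deg(x\otimes y)=\deg x+\deg y+\Lambda(\operatorname{wt}x,\operatorname{wt}y),$$
so that $\operatorname{ch}$ is multiplicative. Graded algebras and modules are understood with respect to this rule.

### 6.1. The shuffle algebra

For $\alpha\in\mathbb N^I$, take variables $z_{i,a}$ with $1\le a\le\alpha_i$. Let $\mathrm{Sym}_\alpha$ be the ring of polynomials that are symmetric in the variables attached to each $i$. Let $\mathrm{Alt}_\alpha$ be the free $\mathrm{Sym}_\alpha$-module generated by the product of the Vandermonde determinants.

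For a word $\mathbf i$ of content $\alpha$, match its variables with the $z_{i,a}$ in order, and put
$$e_{\mathbf i}[Q]=\operatorname{Alt}\Big(Q\prod_{a<b}\zeta_{i_ai_b}(z_a,z_b)\Big),$$
where $\operatorname{Alt}$ is the signed sum over $\prod_iS_{\alpha_i}$. These elements span a $\mathrm{Sym}_\alpha$-submodule $H_\alpha\subseteq\mathrm{Alt}_\alpha$.

Concatenation of words is the signed shuffle product with kernel $\zeta$; compare [KS]. It makes $H=\bigoplus_\alpha H_\alpha$ a graded algebra. The generators $e_i(z^r)$ have weight $\beta_i$ and degree $d_i(2r+1)$, and
$$e_i(p)^2=0,\qquad e_{ij}[Q\zeta_{ji}]=e_{ji}[Q\zeta_{ij}]\quad(i\ne j).\tag{6.1}$$
Write $H_n$ and $H_{\ge n}$ for the parts with $|\alpha|=n$ and $|\alpha|\ge n$, and put $H_+=H_{\ge1}$.

Let $S=\Bbbk[h_{i,r}:i\in I,\ r\ge1]$, with $\deg h_{i,r}=2rd_i$. Put $h_i(u)=1+\sum_rh_{i,r}u^r$. On a tensor product of $S$-modules, $h_i(u)$ acts as $h_i(u)\otimes h_i(u)$. On $H_\alpha$ it acts by multiplication by $\prod_a(1-uz_{i,a})$. The product of $H$ is then $S$-linear.

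**Lemma 6.1.** *Let $U,U'$ be finite-dimensional graded $S$-modules. Then $\operatorname{Hom}_S(U,U'\otimes H_\alpha)=0$ if $|\alpha|\ge1$, and $\operatorname{Ext}^1_S(U,U'\otimes H_\alpha)=0$ if $|\alpha|\ge2$.*

*Proof.* By filtering, we may assume $U=U'=\Bbbk$. The first claim holds because $H_\alpha$ is torsion-free over $\mathrm{Sym}_\alpha$.

If $|\alpha|\ge2$, two of the $h_{i,r}$ form a regular sequence on $\mathrm{Alt}_\alpha$. So $\operatorname{Ext}^1_S(\Bbbk,H_\alpha)=\operatorname{Hom}_S(\Bbbk,\mathrm{Alt}_\alpha/H_\alpha)$.

In case (A), the quotient $\mathrm{Alt}_\alpha/H_\alpha$ is zero, because the letters can be ordered so that all factors $\zeta$ equal $1$.

In case (P), put $d=\min_id_i$. The translations $z_{i,a}\mapsto z_{i,a}+s^{d_i/d}$, for $s\in\Bbbk$, preserve every $\zeta_{ij}$ and hence preserve $H_\alpha$. So they permute the finitely many associated primes of $\mathrm{Alt}_\alpha/H_\alpha$ over $\mathrm{Sym}_\alpha$. The origin has an infinite orbit, so it is not an associated prime. ∎

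### 6.2. Bimodules and their fibres

By a *bimodule* we mean a graded $H$-bimodule $P$ with a graded $S$-action, such that:

- both actions of $H$ are $S$-linear;
- $P$ is free as a graded right $H$-module;
- the **fibre** $V=P/PH_+$ has finite-dimensional weight spaces, with weights in a finite union of sets $g+M^+$.

Morphisms preserve all this structure. Bimodules are closed under $\otimes_H$, and the character of the fibre is multiplicative. We have $PH_{\ge n}/PH_{\ge n+1}=V\otimes H_n$. In any fixed weight, $PH_{\ge n}$ vanishes for large $n$.

The operators $e_i(p)$ and the ring $S$ act on $V$. We now recover $f$ and $\psi$. Consider the exact sequence
$$0\to\textstyle\bigoplus_jV[z_j]\to P/PH_{\ge2}\to V\to0.$$
Let $\hat P$ be its pushout along the inclusions $V[z_j]\subset V[z_j^{\pm1}]$. In each weight, $\sum_jh_{j,1}$ is invertible on $\bigoplus_jV[z_j^{\pm1}]$ and nilpotent on $V$. So there is a unique $S$-linear section $s:V\to\hat P$. Define $f_j$ by
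$$s(x)=\sum_j\sum_{r\ge0}f_j(z^r)x\;z_j^{-r-1}\quad\text{modulo }P/PH_{\ge2}.$$

**Lemma 6.2.** *There are $\psi_i(z)\in\operatorname{End}(V_m)[z^{\pm1}]$ such that*
$$e_i(p)s(x)-s(e_i(p)x)=p(z_i)\psi_i(z_i)x.\tag{6.2}$$
*Their coefficients commute with each other and with $S$. After $f_i$ and $\psi_i$ are multiplied by $(-1)^{n_i}$, the space $V$ is a representation in the sense of Section 3.*

Here $n_i$ is the coefficient of $\beta_i$, measured from any base point in each coset of $\sum_j\mathbb Z\beta_j$.

*Proof.* The left side of (6.2) is an $S$-linear map $\Theta:V_m[z_i]\to\bigoplus_jV[z_j^{\pm1}]$. Its $j$-th component vanishes for $j\ne i$, because $h_{j,1}$ is nilpotent on the source and invertible on that component.

Let $C_N\in S$ be the coefficient of $u^N$ in $h_i(u)^{-1}$. For large $N$ it acts invertibly on $V_m[z_i^{\pm1}]$, and $C_{N+1}=z_iC_N$ there. Hence $\Theta$ commutes with $z_i$. This gives (6.2), and shows that $\psi_i$ commutes with $S$.

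Taking polar parts in (6.2) gives
$$e_i(p)f_j(q)-f_j(q)e_i(p)=\delta_{ij}\operatorname{Res}pq\psi_i.$$

Next apply the relations (6.1) to $s(x)$, and take the component in $V[z_i^{\pm1}]$. For $i\ne j$ we get $\zeta_{ji}\psi_ie_j=\zeta_{ij}e_j\psi_i$, which is (R2). For $i=j$ we get
$$p\,\{\psi_i,e_i(q)\}+q\,\{\psi_i,e_i(p)\}=0.$$
Taking $q$ to be a high power of $z$ shows that $\psi_i$ anticommutes with $e_i$. The stated signs now give (R1) and (R2). The degrees are correct because $s$ is homogeneous.

Finally, let $b\in P_m$ have image $\bar b\in V$. If $p$ is divisible by a high enough power of $z$, then (6.2) gives
$$e_i(p)b=p\,\psi_i\bar b\quad\text{in }V\otimes H_1.\tag{6.3}$$
Applying this twice gives $e_{ij}[Q]b=\operatorname{Alt}\big(Q\zeta_{ij}\psi_i(z)\psi_j(w)\big)\bar b$ in $V\otimes H_2$, for $Q$ divisible by a high power of $zw$. By (6.1), $\psi_i(z)$ and $\psi_j(w)$ commute. ∎

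Choose characters $\chi_i:M\to\Bbbk^\times$ with $\chi_i(\beta_i)=-1$, and with $\varphi_{ij}(z,0)=\chi_i(\beta_j)z^{b_{ij}}$ for $j\ne i$.

**Definition.** $\mathcal O$ is the category of bimodules for which $\psi_i(z)-\chi_i(m)z^{m_i}$ is nilpotent on $V_m[z^{\pm1}]$ for all $i$ and $m$, with $\psi_i$ as in (6.2). The category $\mathcal C\subset\mathcal O$ consists of the objects with finite-dimensional fibre.

Call a graded subspace of $V$ *stable* if it is preserved by $e$, $f$, $\psi$ and $S$.

**Proposition 6.3.** *The fibre functor is faithful, and every stable subspace is the fibre of a subobject. The categories $\mathcal O$ and $\mathcal C$ are abelian and monoidal. The fibre functor and the tensor product are exact.*

*Proof.* *Faithfulness.* Suppose a nonzero morphism $P\to P'$ vanishes on fibres. Let $n\ge1$ be maximal such that its image lies in $P'H_{\ge n}$. It induces a nonzero $S$-linear map $V\to V'\otimes H_n$. This contradicts Lemma 6.1.

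*Lifting a stable subspace $U$ to a right submodule.* We construct $S$-stable right submodules $P_n=U_nH+PH_{\ge n}$, where $U_n\subset P$ is a graded lift of $U$. Let $P_1$ be the preimage of $U$. Given $P_n$, there is an exact sequence of $S$-modules
$$0\to(V/U)\otimes H_n\to P_n/P_nH_+\to U\to0.$$
For $n=1$ it is split by $s$, because $U$ is $f$-stable. For $n\ge2$ it splits in each weight by Lemma 6.1. Lift a graded splitting to obtain $U_{n+1}$. Then $P_{n+1}=U_{n+1}+P_nH_+$ is $S$-stable.

The $P_n$ stabilize in each weight. Their intersection $P_U$ is $S$-stable, and it is generated by lifts of a basis of $U$. So $P_U$ and $P/P_U$ are free right modules.

*The lift is a left submodule.* Suppose $e_i(p)P_U\subseteq P_U+PH_{\ge n}$ for all $p$. We obtain an $S$-linear map $U[z_i]\to(V/U)\otimes H_n$. It suffices to show that this map vanishes, since we can then increase $n$.

- For $n=0$, it vanishes because $U$ is $e$-stable.
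- For $n=1$, it vanishes on high powers of $z_i$, by (6.3) and $\psi$-stability. So in each weight it factors through a finite-dimensional module, and it vanishes by Lemma 6.1.
- For $n\ge2$, the elements $h_{i,2}$ and $h_{j,1}$ ($j\ne i$) are all nilpotent on $U_m[z_i]$. For each $\alpha$ with $|\alpha|=n$, one of them is injective on $(V/U)\otimes H_\alpha$. So the map vanishes.

*Abelian structure.* The operators on fibres are natural. So for a morphism $P\to P'$, the kernel and image of the map on fibres are stable. Lift them to subobjects $K\subseteq P$ and $J\subseteq P'$. By faithfulness, the morphism factors through a map $P/K\to J$. This is a map of free right modules that is bijective on fibres, so it is an isomorphism. Hence kernels and cokernels exist, and the fibre functor is exact. Short exact sequences split as right modules and all objects are right-free, so $\otimes_H$ is exact in both variables.

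*Tensor products stay in $\mathcal O$.* Choose homogeneous right bases of $P$ and $P'$, and compute $\psi_i$ on $b\otimes b'$ using (6.3). The terms of $e_i(p)b$ with coefficients in $H_1$ contribute $\psi_i\otimes\psi_i$. The terms with coefficients in $H_{\ge2}$ involve basis vectors of smaller height than $b$. So $\psi_i$ is block triangular, with diagonal blocks $\psi_i\otimes\psi_i$. The nilpotency condition follows. ∎

### 6.3. Simple objects

For dominant $g$, let $\sigma_g$ be the injective endomorphism of $H$ that multiplies $H_\alpha$ by $\prod_{i,a}\big(\chi_i(g)z_{i,a}^{g_i}\big)$. We use it to twist the regular bimodule in two ways:

- $P_g^+$ is $H$ with its left action twisted by $\sigma_g$, and with $1$ placed in weight $g$;
- $P_g^-$ is $H$ with its right action twisted by $\sigma_g$, and with $1$ placed in weight $-g$.

**Lemma 6.4.** *Both $P_g^+$ and $P_g^-$ belong to $\mathcal O$.*

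*Proof.* The fibre of $P_g^+$ is one-dimensional, with $\psi_i=\chi_i(g)z^{g_i}$. For $P_g^-$, put $K=\sigma_g(H)$, so that the fibre is $V=H/HK_+$.

*Finite-dimensional weight spaces.* For any word $\mathbf i$ and letter $j$ with variable $w$,
$$e_{j\mathbf i}\Big[Q\,w^{g_j}\prod_a\zeta_{i_aj}(z_a,w)\Big]=\pm\,e_{\mathbf ij}\Big[Q\,w^{g_j}\prod_a\zeta_{ji_a}(w,z_a)\Big]\in HK_+.$$
The product on the left has a nonzero constant as its leading coefficient in $w$. So $V_\alpha$ is spanned by the spaces $e_j(w^r)V_{\alpha-\varepsilon_j}$ with $r$ bounded. By induction it is finite-dimensional.

*Freeness.* Let $(x_a)$ be homogeneous lifts of a basis of $V$. They generate $H$ as a right $K$-module. Suppose $\sum_ax_ay_a=0$ is a nontrivial homogeneous relation with $y_a\in K$. Among the contents of those $x_a$ with $y_a\ne0$, choose $\alpha'$ with $|\alpha'|$ maximal.

Split the variables into a set $z'$ of content $\alpha'$ and its complement $z''$. Divide the relation by the product of all factors $\zeta(z',z'')$. Expand the result in powers of $z'$, with Laurent polynomials in $z''$ as coefficients.

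Write each $x_ay_a$ as a sum of words $e_{\mathbf i}[Q]$. Sort the terms of $\operatorname{Alt}$ according to the subword $\mathbf j$ that receives the variables $z'$. In the terms for a given $\mathbf j$, the coefficient of each monomial in $z''$ has the form $e_{\mathbf j}[Q']$. Each variable of $\mathbf j$ divides $Q'$ at least as often as it divides $Q$.

If $\mathbf j$ contains a letter of $y_a$, these coefficients therefore lie in $HK_+$. Otherwise, by maximality, $\mathbf j$ consists of all the letters of $x_a$, and the terms sum to $\pm x_a(z')y_a(z'')$. Reducing modulo $HK_+$ gives $\sum\pm\bar x_a\otimes y_a=0$, summed over the $x_a$ of content $\alpha'$. This contradicts the independence of the $\bar x_a$.

*Nilpotency.* By (6.3), $\psi_i=\chi_i(-g)z^{-g_i}$ on the class of $1$. This class generates $V$ under the $e_j$. The commutation relations between $\psi_i$ and $e_j$ give the condition in all other weights. ∎

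**Proposition 6.5.** *Up to isomorphism and degree shift, $\mathcal O$ has exactly one simple object $\mathbf L(g)$ for each $g\in M$. Its fibre has character $\operatorname{ch}L(g)$.*

*Proof.* Let $P\ne0$, and let $g$ be a weight of minimal height in its fibre. The $f$'s kill $V_g$. The coefficients of the $\psi_i$ and $h_i$ are commuting homogeneous operators on $V_g$. So they have a homogeneous common eigenvector $x$, and it satisfies $\psi_ix=\chi_i(g)z^{g_i}x$. The span $U$ of the vectors $e_{\mathbf i}[Q]x$ is stable. By Lemma 3.1(c), it surjects onto a shift of $L(g)$.

The kernel is preserved by $e$, $f$ and $\psi$. A vector of weight other than $g$ lies in the kernel exactly when all the $f_j(q)$ send it into the kernel. The map $V\to\bigoplus_jV[z_j^{\pm1}]/V[z_j]$ defining $f$ is $S$-linear. So, by induction on height, the kernel is also $S$-stable.

By Proposition 6.3, $P$ has a subquotient whose fibre is a shift of $L(g)$. This subquotient is simple, because every nonzero $f$-stable graded subspace of $L(g)$ contains $\mathbf 1$. In particular, every simple object has such a fibre.

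For existence, write $g=g^+-g^-$ with $g^\pm$ dominant, and apply the above to $P^+_{g^+}\otimes_HP^-_{g^-}$.

For uniqueness, take two simple objects with highest vectors $x,x'$ of the same weight and degree. The vector $(x,x')$ generates a proper subobject of their direct sum. This subobject surjects onto both summands, so they are isomorphic. ∎

## 7. Proof of Theorem A

The category $\mathcal C$ has finite length, because its fibre functor is exact and faithful. Its simple objects are the shifts of the $\mathbf L(g)$ with $\dim L(g)<\infty$. Their characters have distinct leading terms. So the character of the fibre embeds $K_0(\mathcal C)$ as a subring of the quantum torus. This remains true after setting $v=1$.

The standard kernel is nondegenerate by Section 5. By Theorem 4.1, each of these characters is the character of a finite-dimensional module $L(g')$ in every seed. With Lemma 3.1(a), this proves (3) and the inclusion $K_0(\mathcal C)\subseteq\mathcal U$.

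The same theorem shows that every cluster monomial is the class of a simple object. Its square is again a cluster monomial, so that object is real. This proves (1) and (2).

For (4), suppose there is a reddening sequence. By Proposition 5.2 we may assume that it goes from our seed $t$ to some $t^*$. We adapt an argument of Qin [Q2].

*Every $L(g)$ is finite-dimensional.* Write $g=g^+-g^-$ with $g^\pm$ dominant. By (2.3), $\operatorname{ch}L(-g^-)$ is a cluster monomial of $t^*$. The object $\mathbf L(g)$ is a subquotient of $P^+_{g^+}\otimes_H\mathbf L(-g^-)$, which lies in $\mathcal C$.

Now let $Z\in\mathcal U$. In each seed, triangularity gives a unique formal expansion
$$Z=\sum_ga_g\operatorname{ch}L(g),\qquad a_g\in\mathbb Z[v^{\pm1}],\qquad g\in\operatorname{supp}Z+M^+.\tag{7.1}$$
We must show that the sum is finite.

*The expansion is compatible with mutation.* Grade two adjacent tori by $M/\mathbb Z\beta_k$, giving $X'^{\,m}$ the class of $\tau m$. The two gradings agree on the intersection of the tori. Measure classes by a linear function that is $0$ on $\beta_k$ and $1$ on the other $\beta_j$.

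The lowest component of $\operatorname{ch}L(g)$ is $X^g$ if $g_k\ge0$, and is $X'^{\,\mu_kg}$ if $g_k<0$. Every homogeneous element of the intersection is a finite combination of such monomials: expand it in the first torus if $m_k\ge0$, and in the second otherwise.

Successively removing lowest components of $Z$ therefore gives one expansion that is valid in both seeds. By triangularity it agrees with (7.1) in each of them. Hence $a_g=a'_{\mu_kg}$.

*The expansion is finite.* Suppose $a_g\ne0$, and let $g^*$ be the corresponding vector in $t^*$. Then $g^*\in\Phi+\sum_i\mathbb N\beta_i^*$, where $\Phi$ is the finite support of $Z$ in $t^*$. By (2.3), $\gamma g^*\in\gamma\Phi-M^+$.

Write $\operatorname{ch}L(g)=\sum_mc_mX^{*m}$ in $t^*$, so that $c_{g^*}=1$. Order $M$ by the cone $M^+$. When we expand this sum in $t$, the minimal elements of $\{\gamma m:c_m\ne0\}$ survive as exponents. So this whole set lies in $g+M^+$. In particular,
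$$g\in\gamma g^*-M^+\subseteq\gamma\Phi-M^+.$$
Also $g\in\operatorname{supp}Z+M^+$. The $\beta_i$ are linearly independent, so only finitely many $g$ satisfy both conditions. Hence $Z\in K_0(\mathcal C)$. ∎
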